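\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\ad}{{\rm ad}\,}
\renewcommand{\d}{\partial}
\renewcommand{\div}{{\rm div}\,}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large Stabilizing the Three-dimensional Euler Equations

\smallskip

by Fast Oscillating Forces, without Damping or Viscosity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip1cm

{\bf Abstract.}
We construct a smooth time periodic force, with zero average and finitely many Fourier modes, for which the incompressible Euler equations on $\T^n$, $n\ge3$, have an asymptotically stable periodic solution. The equations contain no viscosity and no friction, and the force does not depend on the solution. At frequency $\Omega$, every initial datum of size at most $c\Omega$ in $H^s$, $s>n/2+3$, generates a global regular solution, which converges to the periodic flow strongly in $H^s$. The reason is that suitable oscillating shear flows produce an effective damping comparable to $(-\Delta)^{-1}$. The same force stabilizes the Navier-Stokes equations at every small viscosity, and the inviscid limit holds uniformly for all times.

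\vskip0.5cm

\section{Introduction}

Cyranka, Mucha, Titi and Zgliczy\'nski \cite{CMTZ} proved that a rapidly oscillating force reduces the long-time dynamics of the two-dimensional Navier-Stokes and damped Euler equations to a single periodic orbit. They obtained the same conclusion for Leray-Hopf solutions in three dimensions. In their argument the oscillations make the response of the fluid small, and the contraction comes from viscosity or friction. Here we ask whether oscillations alone can produce the contraction. We show that they can, in every dimension $n\geq 3$. In particular, a periodic force can make all solutions of the three-dimensional Euler equations that start in a given Sobolev ball, however large, regular for all times and convergent to one flow. Without a force, smooth solutions on $\T^3$ may blow up, according to the recent work \cite{ABC}.

Other results on global regularity by fast oscillations in a periodic box use viscosity. This is so for fast rotation \cite{BMN} and for transport noise \cite{FL,Ag}. For ideal fluids, asymptotic stability has been obtained by mixing near the plane Couette flow \cite{BeM}, where the vorticity converges only weakly, and by dispersion near the rigid rotation of $\R^3$ \cite{GPW,RT}, where perturbations escape to infinity. On $\T^3$, Baldi and Montalto \cite{BM} constructed quasi-periodic solutions of the forced Euler equations, and Franzoi and Montalto \cite{FM} proved a time-uniform inviscid limit for such solutions in two dimensions. These are results about particular solutions. Control theory can steer a fluid by forces that depend on the datum \cite{AS,Ne} or on the current state \cite{Co}. We know of no earlier example of an Euler flow on a compact domain, driven by a prescribed body force, that is asymptotically stable in a norm controlling the vorticity.

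Several ingredients of the proof are borrowed. Generating commutators by oscillations is the basic idea of vibrational and geometric control \cite{Me,AS}. The pseudodifferential description of the linearized Euler flow comes from the theory of short-wave instabilities \cite{FV,LH,Sh}. The action of small-scale flows on large scales used in Lemma 3 is related to the anisotropic kinetic alpha effect \cite{FSS}. Energy estimates for a damping that weakens at high frequencies go back to work such as \cite{HK}. The new step is the construction of a flow whose linearized period map is dissipative at all wave numbers at once.

Section 2 describes the results and the mechanism. The periodic flow is built in Section 3, and its nonlinear stability is proved in Section 4. Section 5 concerns the Navier-Stokes equations. The Appendix collects the facts that we need about pseudodifferential operators.

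\section{Settings and motivation}

Let $\T^n=(\R/2\pi\Z)^n$ with $n\geq3$. We study
\begin{equation}\label{E}
 v_t+v\cdot\nabla v-\epsilon\Delta v+\alpha v+\nabla\Pi=F,\qquad \div v=0,\qquad v|_{t=0}=v_0,
\end{equation}
with $\epsilon,\alpha\geq0$. Our main interest is the case $\epsilon=\alpha=0$, which is excluded in \cite{CMTZ}.

We write $H^s$ for the space of divergence-free fields of zero mean with the norm $\|v\|_s^2=\sum|k|^{2s}|\hat v_k|^2$ and scalar product $(\cdot,\cdot)_s$. Let $P$ be the orthogonal projection onto $H^0$, and set
$$
B(a,b)=P(a\cdot\nabla b),\qquad L_Uu=-B(U,u)-B(u,U).
$$
Thus $u_\tau=L_Uu$ is the Euler system linearized at $U$.

A {\it shear} is a real field $f(m\cdot x)a$, where $m\in\Z^n\setminus\{0\}$, $a\cdot m=0$, and $f$ is a trigonometric polynomial of zero mean. A {\it stirring} is a smooth field $U(x,\tau)$, compactly supported in $0<\tau<1$, that involves finitely many Fourier modes and is a shear at each instant. We extend it to be $1$-periodic in $\tau$. Since $U\cdot\nabla U=0$, the flow
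\begin{equation}\label{vper}
 v_{per}(x,t)=\Omega\, U(x,\Omega t),\qquad T_{per}=1/\Omega,
\end{equation}
solves \eqref{E}, for $\epsilon=\alpha=0$, with the force
\begin{equation}\label{force}
 F(x,t)=\Omega^2(\d_\tau U)(x,\Omega t).
\end{equation}
This force has zero average in space and in time. The amplitude $\Omega^2$ is dictated by the scaling of the Euler equations.

\smallskip

\noindent{\bf Description of the results.}

\smallskip

{\it 1. The periodic flow.} There is a stirring $U$ whose linearized period map is close to $I+\kappa\Delta^{-1}$, $\kappa>0$, with an error that is small compared with $\kappa\Delta^{-1}$ at all frequencies. This is Theorem 1 in Section 3.

\smallskip

{\it 2. Global regularity and stability for the Euler equations.} Let $s>n/2+3$ and $v_0\in H^s$. If $\Omega\geq C\|v_0\|_s$, the solution with the force \eqref{force} is global, and
$$
\|v(t)-v_{per}(t)\|_s\to0\quad\mbox{as }t\to\infty .
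$$
For smooth data the convergence holds in $C^\infty$ and is faster than any power of $t$. This is Theorem 2 in Section 4, our main result.

\smallskip

{\it 3. The Navier-Stokes equations.} For $s>3n/2+3$ the same force works at all viscosities $\epsilon\leq c\Omega$. The viscous solution stays within $O(\epsilon^{3/4})$ of the inviscid one for all times. This is Theorem 3 in Section 5.

\smallskip

Unlike in \cite{CMTZ}, the force has to be designed. For example, for $F=f(x_n)e_1\sin\Omega t$ one may add any steady field $g(x_n)e_1$ to a periodic shear solution, so none of these solutions attracts. Our construction gives no explicit bound on the number of modes in $U$. It does not apply to $n=2$, where the coefficient \eqref{c4} below vanishes, and we leave that case open.

\smallskip

\noindent{\bf An illustrative linear model.}

\smallskip

The equation $w_\tau=\Delta^{-1}w$ has the solution $\hat w_k(\tau)=e^{-\tau/|k|^2}\hat w_k(0)$. Hence
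$$
\|w(\tau)\|_r\leq C(1+\tau)^{-(s-r)/2}\|w(0)\|_s,\qquad r\le s .
$$
If $n/2+1<r<s-2$, then $\|\nabla w\|_{L_\infty}$ is integrable in time. This is what the $H^s$ estimate for the Euler nonlinearity requires.

There are two obstacles to obtaining this model from a stirring. First, the damping is so weak that any leftover transport or stretching could overcome it at high frequencies. These effects must therefore cancel exactly over a period. Second, every Galerkin truncation of the forced Euler equations preserves volume in phase space, so it has no attracting orbit. The contraction must come from a flux of phase volume through infinite frequency. Lemma 2 produces such a flux from two travelling shear waves, and Lemma 3 allows us to distribute it among all the modes.

\section{The time periodic flow}

Let $\Psi^j$ be the class of restrictions to divergence-free fields of zero mean of those classical matrix pseudodifferential operators of order $j$ that preserve such fields. The principal symbol $\sigma_j(X)(x,\xi)$ of $X\in\Psi^j$ is an endomorphism of $\xi^\perp$. If it vanishes, then $X\in\Psi^{j-1}$. We also write $\Psi^j$ for scalar operators. The following fact is proved in the Appendix.

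\smallskip

\noindent{\bf (P)} {\it A propagator $T$ of $u_\tau=L_Uu$ is invertible on every $H^s$. If $X\in\Psi^j$, then $T^{-1}XT\in\Psi^j$, with smooth dependence on time and on parameters. If $\sigma_j(X)$ is odd in $\xi$, so is $\sigma_j(T^{-1}XT)$.}

\smallskip

The {\it monodromy} of a stirring is its propagator from $\tau=0$ to $\tau=1$. Let $\cB$ be the Banach algebra of bounded operators $H^{-1}\to H^1$, where the spaces are complexified.

\smallskip

{\it {\bf Theorem 1.} Let $n\geq3$ and $\eta>0$. There are $\kappa\in(0,\eta)$ and a stirring whose monodromy $M$ satisfies}
\begin{equation}\label{main}
 M-I\in\Psi^{-2},\qquad \|M-I-\kappa\Delta^{-1}\|_{\cB}\leq\eta\kappa .
\end{equation}

The proof occupies this section. Put $V_k=\{b\in\mathbb C^n:b\cdot k=0\}$ for $k\neq0$, and $V_0=\{0\}$. Let $P_k$ be the orthogonal projection onto $V_k$. In Fourier variables an operator $X$ has blocks $X_{k'k}:V_k\to V_{k'}$. We say that $X$ has {\it shift} $l$ if its blocks vanish unless $k'=k+l$. Operators of shift zero are {\it multipliers}. We denote their blocks by $X(k)$, and their norm in $\cB$ is $\sup|k|^2|X(k)|$.

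For $a\cdot m=0$ we write $L_{a,m}$ for $L_U$ with $U=ae^{im\cdot x}$. It has shift $m$, and
\begin{equation}\label{Lam}
 L_{a,m}b=-iP_{k'}\big[(a\cdot k')b+(b\cdot k')a\big],\qquad b\in V_k,\quad k'=k+m .
\end{equation}
The size of this block is at most $2|a||k'|$, where $k'$ is the {\it output} frequency.

\smallskip

\noindent{\bf The group of monodromies}

\smallskip

Since $L_U$ is linear in $U$, the change of time $U\mapsto\theta'(\tau)U(x,\theta(\tau))$ does not alter the total propagator. So any finite succession of smooth motions through shears, with finitely many modes, can be turned into a stirring. Running a stirring backwards inverts its monodromy. The monodromies therefore form a group $G$. By (P),
$$
G_2=\{M\in G:\ M-I\in\Psi^{-2}\}
$$
is a normal subgroup. Let $\g$ be the set of $X\in\Psi^{-2}$ for which there is a curve $M(t)\in G_2$, defined for small $|t|$, with $M(t)=I+tX+o(t)$ in $\cB$. Let $\cG$ be the closure of $\g+i\g$ in $\cB$. Our aim is to show that $\Delta^{-1}\in\cG$.

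\smallskip

{\it {\bf Lemma 1.} The set $\g$ is a real vector space, and $[\cG,\cG]\subset\cG$. If $X\in\cG\cap\Psi^{-2}$, then the multiplier $\bar X(k)=X_{kk}$ and all the commutators $[L_{a,m},X]$ belong to $\cG\cap\Psi^{-2}$.}

\smallskip

{\bf Proof.} The curves $M_1(c_1t)M_2(c_2t)$ show that $\g$ is a vector space. Conjugation by an element of $G$, or by a translation, preserves $G_2$ and is bounded on $\cB$. Hence it preserves $\g$ and $\cG$. For $X\in\g$ and $Y\in\cG$ we have $M(t)YM(t)^{-1}=Y+t[X,Y]+o(t)$, which gives $[\cG,\cG]\subset\cG$.

The operator $\bar X$ is the average of the conjugates of $X$ by translations, and these form a continuous family in $\Psi^{-2}$. Finally, for a steady shear $U$ the curve $e^{tL_U}Xe^{-tL_U}$ lies in $\cG$ and is smooth in $\Psi^{-2}$. Its derivative at zero is $[L_U,X]$. Each $L_{a,m}$ is a complex combination of such operators $L_U$. \qed

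\smallskip

\noindent{\bf High frequencies: two travelling waves}

\smallskip

{\it {\bf Lemma 2.} There is a smooth symbol $\sigma(\xi)\in{\rm End}(\xi^\perp)$, homogeneous of degree $-2$, with
\begin{equation}\label{flux}
 \int_{|\xi|=1}\tr\sigma(\xi)\,d\xi\neq0,
\end{equation}
that has the following property. For each $O\in O(n)$ such that $O^Te_n$ is parallel to an integer vector, $\cG\cap\Psi^{-2}$ contains a multiplier with principal symbol $\sigma_O(\xi)=O^T\sigma(O\xi)O$. For $O=I$ this multiplier $\bar X$ satisfies
\begin{equation}\label{rho}
 (\bar X(k)b)_n=\rho(k)b_n,\qquad \rho(k)=\tr\bar X(k),
\end{equation}
whenever $b\in V_k$ and $k$ is not parallel to $e_n$.}

\smallskip

{\bf Proof.} Write $z=x_n$, use primes for $\d_z$, and abbreviate $L_{f(z)e_1}$ to $L_f$. We describe a motion by its displacement $h(z,\tau)e_1$. Its velocity is $fe_1$, with $f=h_\tau$. Let $h_0$ be the function of zero mean with
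$$
h_0'=\delta q,\qquad q(z)=\sin z+\cos3z .
$$
Consider the following loop. First $h$ grows linearly from $0$ to $h_0$. Then it travels, $h=h_0(z-\tau)$ for $0\leq\tau\leq2\pi$. Then it returns linearly to $0$. Call the monodromy $M^+$. Let $M^-$ be the monodromy of the mirror loop $-h(-z,\tau)$, and set $M_\delta=M^-M^+$.

\smallskip

{\it Step 1. Parallel shears almost commute.} Solving for the pressure gives
\begin{equation}\label{Lf}
 L_f=-f\d_1+K_f,\qquad K_fu=-f'u_ne_1+2\nabla\Delta^{-1}(f'\d_1u_n).
\end{equation}
The operator $K_f$ has order zero and commutes with $\d_1$. Its principal symbol is $f'(z)\beta(\xi)$, with a matrix $\beta$ that does not depend on $f$. So the symbol of order zero of $[K_f,K_g]$ vanishes. That of $[f\d_1,K_g]$ is $-\xi_1f'g'\d_{\xi_n}\beta$, which is symmetric in $f$ and $g$. It follows that $[L_f,L_g]\in\Psi^{-1}$. Its symbol of order $-1$ is a homogeneous rational function of $\xi$, and is therefore odd.

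\smallskip

{\it Step 2. $M_\delta\in G_2$.} In the frame moving with the wave, the equation on the travelling part of the loop has the constant generator $\d_z-L_{h_0'}$. Translation by $2\pi$ is the identity, so
$$
M^+=e^{-L_{h_0}}\,e^{2\pi(\d_z-L_{h_0'})}\,e^{L_{h_0}} .
$$
Put $C(t)=e^{-tL_{h_0}}L_{h_0'}e^{tL_{h_0}}$. Since $[\d_z,L_{h_0}]=L_{h_0'}$, we have $e^{-L_{h_0}}\d_ze^{L_{h_0}}=\d_z+\int_0^1C(t)dt$. Thus $M^+=e^{2\pi(\d_z+R)}$, where
$$
R=\int_0^1C(t)\,dt-C(1)=\int_0^1t\,e^{-tL_{h_0}}[L_{h_0},L_{h_0'}]e^{tL_{h_0}}\,dt .
$$
By Step 1 and (P), $R\in\Psi^{-1}$. Its principal symbol is odd in $\xi$ and depends on $x$ only through $z$.

The operator $M^+$ is the propagator over $[0,2\pi]$ for the generator $e^{-\tau\d_z}Re^{\tau\d_z}$. Hence $M^+-I\in\Psi^{-1}$, and its principal symbol
$$
\int_0^{2\pi}\sigma_{-1}(R)(z-\tau,\xi)\,d\tau
$$
is odd in $\xi$ and independent of $x$. The operator $M^-$ is the conjugate of $M^+$ by $u(x)\mapsto-u(-x)$, which replaces $(x,\xi)$ by $(-x,-\xi)$ in symbols. The two symbols of order $-1$ therefore cancel in the product. So $M_\delta-I$ is a smooth family in $\Psi^{-2}$. The curve $t\mapsto M_{\delta+t}M_\delta^{-1}$ shows that
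\begin{equation}\label{X}
 X=(\d_\delta M_\delta)M_\delta^{-1}\in\g .
\end{equation}

{\it Step 3. Reduction to a scalar equation.} By \eqref{Lf}, fields with $u_n=0$ are simply transported, so $M_\delta$ fixes them. For a general solution, $\phi=\Delta u_n$ obeys the Rayleigh equation
$$
\phi_\tau+f\d_1\phi=f''\d_1\Delta^{-1}\phi .
$$
Let $\mu_\delta$ be its monodromy over the double loop. The function $\psi(x,\tau)=\phi(x+he_1,\tau)$ solves
$$
\psi_\tau=J_\tau\psi,\qquad J_\tau=f''\d_1\Delta_h^{-1}\in\Psi^{-1}.
$$
Here $\Delta_h^{-1}$ is the conjugate of $\Delta^{-1}$ by this change of variables. It is self-adjoint, commutes with $\d_1$, and has principal symbol $-\gamma(p,\xi)$, where
$$
p=h',\qquad\gamma(p,\xi)=|\xi-p\xi_1e_n|^{-2}.
$$
Put $J=\oint J_\tau d\tau$. Scalar operators of order $-1$ commute modulo $\Psi^{-3}$, so
$$
\mu_\delta=I+J+\tfrac12J^2\quad{\rm mod}\ \Psi^{-3}.
$$
The linear parts of the loops are traversed once in each direction and do not contribute to $J$. On the two travelling parts, $p=\delta q(\pm z-\tau)$. There $p_{z\tau}=\mp\delta q''$ and $p_{zz\tau}=-\delta q'''$. Hence
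$$
\sigma_{-1}(J)=-i\xi_1\oint\gamma(p,\xi)p_{z\tau}\,d\tau=0,
$$
and $\sigma_{-2}(\mu_\delta-I)=\sigma_{-2}(J)$.

The self-adjoint part of $J_\tau$ is $\frac12\d_1[f'',\Delta_h^{-1}]$. It has order $-2$ and principal symbol $\frac12\xi_1f'''\d_{\xi_n}\gamma=-\frac12p_{zz\tau}\d_p\gamma$. Adding the two travelling parts and integrating by parts twice, we find
\begin{equation}\label{sym}
 {\rm Re}\,\sigma_{-2}(\mu_\delta-I)=\delta\int_0^{2\pi}\d_p\gamma(\delta q,\xi)\,q'''\,dz
 =\frac{\delta^3}2\int_0^{2\pi}\d_p^3\gamma(\delta q,\xi)\,(q')^3\,dz .
\end{equation}

{\it Step 4. The average over directions.} Let $\Gamma(p)$ be the mean of $\gamma(p,\cdot)$ over the unit sphere. It is a smooth even function. On the sphere $\gamma=(1-2p\xi_1\xi_n+p^2\xi_1^2)^{-1}$, and the coefficient of $p^4$ in its Taylor series is $\xi_1^4(16\xi_n^4-12\xi_n^2+1)$. The means of $\xi_1^4$, $\xi_1^4\xi_n^2$ and $\xi_1^4\xi_n^4$ are
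$$
\frac3{n(n+2)},\qquad\frac3{n(n+2)(n+4)},\qquad\frac9{n(n+2)(n+4)(n+6)} .
$$
So the coefficient of $p^4$ in $\Gamma$ is
\begin{equation}\label{c4}
 c_4=\frac{3(n-2)}{(n+2)(n+4)(n+6)}>0 .
\end{equation}
Moreover,
$$
\int_0^{2\pi}q(q')^3dz=\int_0^{2\pi}\big(\cos3z\cos^3z-9\sin z\cos^2z\sin3z\big)dz=-2\pi .
$$
Since $\Gamma'''(p)=24c_4p+O(p^3)$, the spherical mean of \eqref{sym} is $-24\pi c_4\delta^4+O(\delta^6)$. We fix a value of $\delta$ at which the derivative of this mean is not zero.

Let $\bar X\in\cG$ be the diagonal part of \eqref{X}, and let $\sigma=\sigma_{-2}(\bar X)$. The operator $X$ annihilates fields with $u_n=0$, and it acts on $\Delta u_n$ as $(\d_\delta\mu_\delta)\mu_\delta^{-1}$. This gives \eqref{rho}, with $\rho(k)$ the diagonal entry of the latter operator. Hence ${\rm Re}\,\tr\sigma$ is the $\delta$-derivative of \eqref{sym}, and \eqref{flux} follows.

\smallskip

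{\it Step 5. Other directions.} If $O^Te_n=m/|m|$ with $m\in\Z^n$, use the displacement $|m|^{-1}h(m\cdot x,\tau)O^Te_1$. The similarity $y=|m|Ox$ turns it into $h(y_n,\tau)e_1$ and preserves the linearized Euler equations. Symbols are computed by local formulas, which do not depend on the lattice of periods. The same argument therefore gives a multiplier in $\cG$ with principal symbol $|m|^2\sigma_O$. \qed

\smallskip

\noindent{\bf Low frequencies}

\smallskip

{\it {\bf Lemma 3.} Every operator with finitely many nonzero blocks belongs to $\cG$.}

\smallskip

{\bf Proof.} Let $\cF$ be the space of elements of $\cG$ with finitely many nonzero blocks.

\smallskip

{\it Step 1. $\cF\neq\{0\}$.} Take $\bar X$ and $\rho$ from Lemma 2. We have $\rho(k)=\tr\sigma(k)+O(|k|^{-3})$. By \eqref{flux} there is $k$ with $|k_1|\geq2$ and $\rho(k)\neq0$. Since $\rho(k+je_n)\to0$ as $j\to\infty$, we may choose $k$ with $|k_1|\geq 2$ so that
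$$
\lambda=\rho(k+e_n)-\rho(k)\neq0 .
$$
Let $L=L_{e_1,e_n}$. For $b\in V_k$, formula \eqref{Lam} gives $(Lb)_n=c\,b_n$, where
$$
c=-ik_1\frac{|k|^2-1}{|k+e_n|^2}\neq0 .
$$
The operators $Y_j=(\ad\bar X)^jL$, $j\geq1$, have shift $e_n$ and lie in $\cG$ by Lemma 1. By \eqref{rho}, $(Y_jb)_n=\lambda^jc\,b_n$ for $b\in V_k$.

Let $\mathcal V\subset\cG$ be the closed span of the $Y_j$. The map $\ad\bar X$ preserves $\mathcal V$. It is compact on the space of operators of shift $e_n$, since truncating $\bar X$ to finitely many blocks approximates it in norm by maps of finite rank. Fix $b\in V_k$ with $b_n=1$. The functional $\ell(Y)=(Yb)_n$ is nonzero on $\mathcal V$ and satisfies $\ell\circ\ad\bar X=\lambda\ell$ there. By the Fredholm alternative there is $Y\in\mathcal V\setminus\{0\}$ with $[\bar X,Y]=\lambda Y$. The blocks of $\bar X$ tend to zero at infinity, so this equation forces all but finitely many blocks of $Y$ to vanish.

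\smallskip

{\it Step 2. One-sided multiplication.} For $l\in\Z^n$ and orthonormal $e,e''\in\R^n$, define an operator $E$ of shift $l$ by
\begin{equation}\label{Edef}
 Eb=(b\cdot e)(e''\cdot k')P_{k'}e'',\qquad b\in V_k,\quad k'=k+l .
\end{equation}
We claim that $EY\in\cF$ and $YE\in\cF$ for all $Y\in\cF$.

Choose a unit vector $e'$ orthogonal to $e$ and $e''$. For large $N$, and for $j\in\Z^n$ with $|j|\leq N^{3/4}$, put
$$
m_1=\lfloor Ne\rfloor+j,\qquad m_2=\lfloor Ne'\rfloor+j,\qquad m_3=l-m_1-m_2,
$$
$$
a_1=P_{m_1}e',\qquad a_2=P_{m_2}e'',\qquad a_3=P_{m_3}e'',\qquad L_i=L_{a_i,m_i}.
$$
Integer parts are taken componentwise. For fixed $k$ and $b\in V_k$, formula \eqref{Lam} gives, uniformly in $j$ as $N\to\infty$,
$$
L_1b=-iN(b\cdot e)e'+o(N),\qquad L_2L_1b=-N^2(b\cdot e)e''+o(N^2),
$$
$$
L_3L_2L_1b=2iN^2Eb+o(N^2).
$$
In the opposite order, $L_3b=iN(b\cdot(e+e'))e''+o(N)$. The next output frequency is $-Ne+o(N)$, and $e\cdot e''=0$. So $L_2L_3b=o(N^2)$ and $L_1L_2L_3b=o(N^2)$.

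By Lemma 1, $\cG$ contains
\begin{equation}\label{triple}
 [L_3,[L_2,[L_1,Y]]]=L_3L_2L_1Y-YL_1L_2L_3+\mbox{six mixed terms}.
\end{equation}
In a mixed term, the $L_i$ with $i$ in a nonempty proper subset $S\subset\{1,2,3\}$ stand to the left of $Y$, and the others to the right. The factor immediately to the right of $Y$ has bounded output frequency. Hence the blocks of the term have size $O(N^2)$. Their input and output frequencies lie within $O(1)$ of $m_S=\sum_{i\in S}m_i$, so the term has norm $O(N^4)$ in $\cB$.

For fixed $N$ and $S$, the vector $m_S$ is a constant plus $\pm j$ or $\pm2j$. Each frequency therefore occurs as an input or an output for only $O(1)$ values of $j$. By Schur's test, the {\it sum} of the mixed terms over all $j$ still has norm $O(N^4)$.

Now divide \eqref{triple} by $N^2$ and average over $j$. The mixed terms contribute $O(N^{2-3n/4})$, which tends to zero because $n\geq3$. The other two terms have their blocks in a fixed finite set, and their contribution tends to $2iEY$. Thus $EY\in\cF$. The commutator $[L_1,[L_2,[L_3,Y]]]$ gives $YE\in\cF$ in the same way.

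\smallskip

{\it Step 3. Conclusion.} Let $d\in\R^n$. By rotation invariance, the mean of $(d\cdot e)(b\cdot e)\,e''\otimes e''$ over orthonormal pairs has the form
$$
\beta_0(b\cdot d)I+\beta_1(b\otimes d+d\otimes b).
$$
Contracting indices gives $n\beta_0+2\beta_1=1/n$ and $\beta_0+(n+1)\beta_1=0$, so $\beta_1\neq0$. For $l=0$, the mean of $(d\cdot e)E$ is thus the scalar multiplier $\beta_1\,d\cdot k$. Consequently $\cF$ is stable under left and right multiplication by polynomials in $k$. By Step 1 it contains an operator with exactly one nonzero block.

Let $y\neq0$ be a vector at some frequency, and let $k'\neq0$. For almost every unit vector $e''$ there is $e\perp e''$ with $y\cdot e\neq0$. So the vectors $Ey$, with $E$ as in \eqref{Edef} and output frequency $k'$, span $V_{k'}$. Similarly, let $\ell\neq0$ be a functional on $V_{k'}$, and let $k\neq0$. For almost every $e''$ we have $(e''\cdot k')\ell(P_{k'}e'')\neq0$. So the functionals $\ell\circ E$ span the dual of $V_k$.

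The blocks of $E$ have rank at most one, so $\cF$ contains a single block $y\otimes\ell$ of rank one. Multiplying it on both sides and taking linear combinations, we obtain every block at every pair of frequencies. \qed

\smallskip

{\bf Proof of Theorem 1.} By Lemma 3, $\cG$ contains all multipliers with $|k|^2|X(k)|\to0$. By Lemma 2 it then contains the multiplier $\sigma_O(k)$ itself, for a dense set of $O\in O(n)$. This multiplier depends continuously on $O$ in the norm of $\cB$. Hence its mean over $O(n)$ lies in $\cG$.

At each $\xi$ the mean symbol commutes with the orthogonal group of $\xi^\perp$, so it equals $c|\xi|^{-2}I$. Here $(n-1)c$ is the spherical mean of $\tr\sigma$, and $c\neq0$ by \eqref{flux}. Therefore $\Delta^{-1}\in\cG$.

The elements of $\g$ are real operators. Taking real parts, we find $X\in\g$ with $\|X-\Delta^{-1}\|_\cB\leq\eta/2$. If $M(t)$ is a curve in $G_2$ tangent to $X$, then $M=M(\kappa)$ satisfies \eqref{main} for small $\kappa>0$. \qed

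\section{The Euler case}

From now on $U$ is a fixed stirring given by Theorem 1 with $\eta=1/10$, and $v_{per}$ is the flow \eqref{vper}. The proof tolerates viscosity and friction, provided that the force keeps $v_{per}$ a solution. So in this section we take
\begin{equation}\label{force2}
 F=\d_tv_{per}-\epsilon\Delta v_{per}+\alpha v_{per}.
\end{equation}
For $\epsilon=\alpha=0$ this is \eqref{force}.

\smallskip

{\it {\bf Theorem 2.} Let $n\geq3$. There is $\nu_0>0$, and for each $s>n/2+3$ there are $c_s,C_s>0$, with the following property. Let $\Omega>0$, $0\leq\epsilon\leq\nu_0\Omega$, $\alpha\geq0$, and
$$
\|v_0\|_s\leq c_s\Omega .
$$
Then \eqref{E}, with the force \eqref{force2}, has a unique global solution $v\in C([0,\infty);H^s)$. It satisfies
\begin{equation}\label{decay}
 \|v(t)-v_{per}(t)\|_j\leq C_s\|v_0\|_s\,(1+\Omega t)^{-(s-j)/2},\qquad0\leq j\leq s,
\end{equation}
and $\|v(t)-v_{per}(t)\|_s\to0$ as $t\to\infty$. If $v_0$ is smooth, then $v$ is smooth, and every Sobolev norm of $v-v_{per}$ decays faster than any power of $t$.}

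\smallskip

{\bf Proof.} Put $\tau=\Omega t$, $\nu=\epsilon/\Omega$ and $v=\Omega(U+u)$. Then
\begin{equation}\label{ueq}
 u_\tau=L_Uu+\nu\Delta u-\tfrac\alpha\Omega u-B(u,u),\qquad u(0)=u_0=v_0/\Omega .
\end{equation}
We use the classical local theory \cite{KP,Ta}. For $s>n/2+1$ and $\nu\geq0$ there is a unique local solution, continuous in $H^s$. It can be continued while its $H^s$ norm is bounded, and it stays smooth if the datum is smooth. Until the last step we assume that $u_0$ is smooth.

\smallskip

\noindent{\it A periodic change of unknown.} Let $T(\tau)$ be the propagator of $L_U$ starting at $\tau=0$, and let $A=M-I$. By \eqref{main}, $\|A\|_\cB\leq1.1\kappa\leq0.11$. So for $0\leq\tau\leq1$ the elliptic operator $I+\tau A$ is invertible, with inverse in $\Psi^0$. Set
$$
Z(\tau)=T(\tau)(I+\tau A)^{-1},\qquad D(\tau)=A(I+\tau A)^{-1},\qquad\tilde\Delta(\tau)=Z^{-1}\Delta Z,
$$
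and extend these periodically. Since $Z(0)=Z(1)=I$, the function $w=Z^{-1}u$ is continuous and piecewise smooth in time. Its Sobolev norms are uniformly comparable to those of $u$, and
\begin{equation}\label{weq}
 w_\tau=Dw+\nu\tilde\Delta w-\tfrac\alpha\Omega w-Z^{-1}B(Zw,Zw).
\end{equation}

\noindent{\it The linear terms.} We have
$$
\|D-\kappa\Delta^{-1}\|_\cB\leq\frac\kappa{10}+\frac{\|A\|_\cB^2}{1-\|A\|_\cB}\leq\frac\kappa2,
$$
so $(Dw,w)_0\leq-\frac\kappa2\|w\|_{-1}^2$. Since $D\in\Psi^{-2}$, the commutator $[|\nabla|^j,D]$ has order $j-3$. Hence, for $j>0$,
$$
(Dw,w)_j\leq-\tfrac\kappa2\|w\|_{j-1}^2+C\|w\|_{j-2}\|w\|_{j-1}\leq-\tfrac\kappa4\|w\|_{j-1}^2+C\|w\|_{-1}^2 .
$$
The operator $\tilde\Delta$ has a negative scalar principal symbol, by \eqref{egorov} in the Appendix. G\aa rding's inequality gives, for $j\geq0$,
$$
(\tilde\Delta w,w)_j\leq-c\|w\|_{j+1}^2+C\|w\|_{-1}^2 .
$$
Choose $\nu_0\le1$ so that $C\nu_0\leq\kappa/4$, where $C$ is the last constant for $j=0$. Put $\cE_0=\|w\|_0^2$. For $j>0$ put $\cE_j=\|w\|_j^2+C_j\|w\|_0^2$, with $C_j$ large enough to absorb the terms $C\|w\|_{-1}^2$ above. For $\nu\leq\nu_0$, the linear terms of \eqref{weq} then contribute at most $-c(\|w\|_{j-1}^2+\nu\|w\|_{j+1}^2)$ to $\frac d{d\tau}\cE_j$. Note that
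$$
\|w\|_{j-1}^2+\nu\|w\|_{j+1}^2\geq2\sqrt\nu\,\|w\|_j^2 .
$$

\noindent{\it The nonlinear term.} Let $r>n/2+1$. The change of unknown loses no derivative. Precisely, we show in the Appendix that, for $j\geq0$,
\begin{equation}\label{tame}
 |(Z^{-1}B(a,Zw),w)_j|\leq C\big(\|a\|_r\|w\|_j+\|a\|_j\|w\|_r\big)\|w\|_j,
\end{equation}
and that the second term on the right can be omitted for $j=0$. Taking $a=Zw$, we obtain
\begin{equation}\label{energy}
 \frac d{d\tau}\cE_j+c\|w\|_{j-1}^2+c\sqrt\nu\,\cE_j\leq C\|w\|_r\,\cE_j .
\end{equation}
For the difference $y=w_1-w_2$ of two solutions, the nonlinear term is $Z^{-1}B(Zw_1,Zy)+Z^{-1}B(Zy,Zw_2)$. We apply \eqref{tame} to the first part and estimate the second directly. This gives
\begin{equation}\label{diff}
 \frac d{d\tau}\|y\|_0^2+c\|y\|_{-1}^2+c\sqrt\nu\,\|y\|_0^2\leq C(\|w_1\|_r+\|w_2\|_r)\|y\|_0^2 .
\end{equation}

\noindent{\it Global existence and decay.} Fix $r$ with $n/2+1<r<s-2$. Put $\theta=\|u_0\|_s$, which we may assume positive, and
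$$
I(\tau)=\int_0^\tau\|w\|_r\,d\tau' .
$$
As long as $I\leq1$, inequality \eqref{energy} gives $\|w\|_s\leq C\theta$. By interpolation,
\begin{equation}\label{interp}
 \|w\|_{-1}^2\geq\|w\|_0^{2+2/s}\|w\|_s^{-2/s}\geq c\,\theta^{-2/s}\cE_0^{1+1/s}.
\end{equation}
So $Y=e^{-CI}\cE_0$ satisfies $Y'\leq-c\theta^{-2/s}Y^{1+1/s}$ and $Y(0)\leq\theta^2$. Hence $\cE_0\leq C\theta^2(1+\tau)^{-s}$. Interpolating again,
\begin{equation}\label{wdecay}
 \|w(\tau)\|_j\leq C\theta(1+\tau)^{-(s-j)/2},\qquad0\leq j\leq s .
\end{equation}
Since $s-r>2$, this yields $I\leq C\theta\leq1/2$ when $\theta\leq c_s$ and $c_s$ is small. By continuity, $I\leq1/2$ on the whole interval of existence. The solution is therefore global, and \eqref{decay} holds.

Now that $I$ is bounded, \eqref{energy} gives $\|w(\tau)\|_j\leq C\|u_0\|_j$ for every $j\geq s$, with $C$ depending on $j$. Repeating the argument from \eqref{interp}, with $j$ in place of $s$, proves the assertion about smooth data.

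\smallskip

\noindent{\it Data in $H^s$.} We use the argument of Bona and Smith \cite{BS}. Let $u^N$ be the solution whose datum is the part of $u_0$ with $|k|\leq2^N$. By the last estimate and \eqref{diff}, there is a square summable sequence $(d_N)$ such that, for all $\tau\geq0$,
$$
\|u^{N+1}-u^N\|_{s+1}\leq2^Nd_N,\qquad\|u^{N+1}-u^N\|_0\leq2^{-Ns}d_N .
$$
The part of $u^{N+1}-u^N$ at frequencies $|k|\sim2^i$ thus has $H^s$ norm at most $C2^{-|i-N|}d_N$. Young's inequality gives, for $N'>N$,
$$
\sup_{\tau\ge0}\|u^{N'}-u^N\|_s^2\leq C\sum_{i\geq N}d_i^2 .
$$
So $u^N$ converges in $H^s$, uniformly on $[0,\infty)$, to the solution with datum $u_0$. The bounds \eqref{wdecay} pass to the limit. Each $\|u^N(\tau)\|_s$ tends to zero as $\tau\to\infty$, and hence so does $\|u(\tau)\|_s$. \qed

\smallskip

\noindent{\bf Forces with a prescribed average}

\smallskip

Oscillations of zero average can also stabilize an ideal fluid that is driven by a steady force, such as a Kolmogorov force of any amplitude.

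\smallskip

{\it {\bf Corollary.} Let $\epsilon=\alpha=0$, and let $\bar F(x)$ be a divergence-free trigonometric polynomial of zero mean. For each $\Omega\geq1$ there are a smooth force of period $1/\Omega$ with time average $\bar F$, and a periodic solution, for which the conclusions of Theorem 2 hold. The constants do not depend on $\Omega$.}

\smallskip

{\bf Proof.} We use the convexification idea of \cite{AS}. The field $\bar F$ is a sum of terms $c\,a\sin(k\cdot x+\vartheta)$ with $a\in\Z^n$ and $a\cdot k=0$. Write $k=m_1+m_2$ with linearly independent $m_1,m_2\in\Z^n\cap a^\perp$. Choose $b\perp m_2$ with $b\cdot m_1=-c$. The term then equals $B(\zeta,\zeta)+B(\tilde\zeta,\tilde\zeta)$, where
$$
\zeta=a\cos(m_1\cdot x+\vartheta)+b\cos(m_2\cdot x),\qquad\tilde\zeta=a\sin(m_1\cdot x+\vartheta)-b\sin(m_2\cdot x).
$$
Thus $\bar F$ is a finite sum $\sum B(\zeta_i,\zeta_i)$.

Take $\chi_i\in C_c^\infty(0,1)$ with $\int(\chi_i')^2=1$, supported in disjoint intervals on which $U$ vanishes. Put $\tilde U=U+\Omega^{-1}\sum\chi_i'(\tau)\zeta_i$. Each added motion retraces itself, so the monodromy is still $M$. The flow $\Omega\tilde U(x,\Omega t)$ is driven by the force $\Omega^2(\d_\tau\tilde U+B(\tilde U,\tilde U))(x,\Omega t)$, whose time average is $\bar F$. The analysis of \eqref{ueq} used only the smoothness of the flow and \eqref{main}. It applies to $\tilde U$ uniformly in $\Omega^{-1}\in[0,1]$. \qed

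\section{The Navier-Stokes case}

We now keep the force \eqref{force} fixed while the viscosity varies.

\smallskip

{\it {\bf Theorem 3.} Let $n\geq3$, $s>3n/2+3$ and $\alpha=0$, and let $F$ be given by \eqref{force}. There are $c,C>0$ such that, if $0<\epsilon\leq c\Omega$ and $\|v_0\|_s\leq c\Omega$, the solution $v^\epsilon$ of \eqref{E} is global and bounded in $H^s$. There is a solution $v_{per}^\epsilon$ of period $1/\Omega$, independent of $v_0$, with
$$
\|v^\epsilon(t)-v^\epsilon_{per}(t)\|_0\leq C\Omega\, e^{-c\sqrt{\epsilon\Omega}\,t}.
$$
If $v^0$ is the solution of the Euler equations with the same datum and force, then}
$$
\sup_{t\geq0}\|v^\epsilon(t)-v^0(t)\|_0\leq C\epsilon^{3/4}\Omega^{1/4}.
$$

{\bf Proof.} We keep the variables of Section 4. By approximation it suffices to derive the estimates for smooth data. Equation \eqref{weq} acquires the source $\nu Z^{-1}\Delta U$. Since $U$ is smooth, the source contributes at most $C\nu\|w\|_{-1}$ to $\frac d{d\tau}\cE_j$. So \eqref{energy} holds with $C\nu^2$ added on the right.

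Take $r=s/3$, so that $n/2+1<r<s-2$, and put $\theta=\|u_0\|_s+\nu^{3/4}$. Suppose that on some initial time interval
\begin{equation}\label{boot}
 \|w(\tau)\|_r\leq\eta_0\big((1+\tau)^{-s/3}+\sqrt\nu\big).
\end{equation}
We fix $\eta_0\le1$ so small that the resulting terms with $\sqrt\nu$ are absorbed on the left of \eqref{energy} and \eqref{diff}. The other term in \eqref{boot} is integrable in time, and we remove it by a bounded integrating factor. For $j=0$ and $j=s$ this gives quantities $\tilde\cE_j$, comparable to $\cE_j$, with
$$
\frac d{d\tau}\tilde\cE_j+c\|w\|_{j-1}^2+c\sqrt\nu\,\tilde\cE_j\leq C\nu^2 .
$$
The case $j=s$ yields $\|w\|_s\leq C\theta$. For $j=0$ we use \eqref{interp} and get
$$
\frac d{d\tau}\tilde\cE_0+c\theta^{-2/s}\tilde\cE_0^{1+1/s}+c\sqrt\nu\,\tilde\cE_0\leq C\nu^2 .
$$
For large $C_1$, the function $C_1(\theta^2(1+\tau)^{-s}+\nu^{3/2})$ is a supersolution, and so it bounds $\tilde\cE_0$. Therefore
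$$
\|w\|_r\leq\|w\|_0^{2/3}\|w\|_s^{1/3}\leq C\theta(1+\tau)^{-s/3}+C\theta^{1/3}\sqrt\nu .
$$
For small $\theta$, inequality \eqref{boot} holds strictly at $\tau=0$, and the last bound improves it by a factor of two. Hence the solution is global, and \eqref{boot} holds for all times.

The source cancels in the difference of two solutions. If both satisfy \eqref{boot}, then \eqref{diff} gives
\begin{equation}\label{contr}
 \|w_1(\tau)-w_2(\tau)\|_0\leq Ce^{-c\sqrt\nu\,\tau}\|w_1(0)-w_2(0)\|_0 .
\end{equation}
Following Serrin \cite{Se}, we apply this to $w(\tau)$ and $w(\tau+1)$. It shows that $w(\cdot+N)$ converges in $H^0$, uniformly in time, as the integer $N$ tends to infinity. The sequence is bounded in $H^s$, so its limit is a $1$-periodic solution that satisfies \eqref{boot}. By \eqref{contr} this limit does not depend on $u_0$ and attracts $w$ at the stated rate.

Finally, let $u^0=Zw^0$ correspond to the Euler solution. By \eqref{wdecay}, $w^0$ also satisfies \eqref{boot}. The difference $y=w-w^0$ solves the viscous difference equation with the source $\nu Z^{-1}\Delta(U+u^0)$, which is $O(\nu)$ in $H^1$. So \eqref{diff} holds with $C\nu^2$ added on the right. Since $y(0)=0$, we obtain $\|y\|_0^2\leq C\nu^{3/2}$ for all $\tau$. Returning to the original variables completes the proof. \qed

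\section{Appendix}

We use the standard calculus of classical pseudodifferential operators on a compact manifold \cite{Ta}: composition, adjoints, changes of variables, and inverses of invertible elliptic operators, all with smooth dependence on parameters.

\smallskip

\noindent{\bf The linearized propagator.} Let $K(\tau)$ be a smooth family of classical matrix operators of order zero. Then so is the solution of $W'=KW$, $W(0)=I$, and so is its inverse. Indeed, the homogeneous terms of the symbol of $W$ solve a triangular system of linear ordinary differential equations. Their asymptotic sum solves the operator equation up to a smoothing error. The exact solution is bounded on every Sobolev space, so by Duhamel's formula it differs from this sum by a smoothing operator. The same argument applies to the equation for $W^{-1}$ and to derivatives in parameters. If $K$ has order $-1$, iterating $W=I+\int KW$ gives the expansions used in Lemma 2.

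Let $U$ be smooth and divergence-free. On divergence-free fields,
$$
L_U=-U\cdot\nabla+K_U,\qquad K_Uu=-u\cdot\nabla U+2\nabla\Delta^{-1}\sum_{i,j}\d_iU_j\,\d_ju_i .
$$
We use this formula to extend $L_U$ to all fields. The operator $K_U$ has order zero and an even principal symbol. Let $\varphi_\tau$ be the flow of $U$, and let $\Phi u=u\circ\varphi_\tau^{-1}$. Then
$$
T=\Phi W,\qquad\mbox{where}\quad W'=(\Phi^{-1}K_U\Phi)W,\quad W(0)=I;
$$
compare \cite{Sh}. So $W$ is an invertible operator of order zero, and its principal symbol $\omega(x,\xi)$ is even in $\xi$. For $X\in\Psi^j$, the operator $T^{-1}XT=W^{-1}(\Phi^{-1}X\Phi)W$ lies in $\Psi^j$ and has principal symbol
\begin{equation}\label{egorov}
 \omega(x,\xi)^{-1}\,\sigma_j(X)\big(\varphi_\tau(x),D\varphi_\tau(x)^{-T}\xi\big)\,\omega(x,\xi).
\end{equation}
This proves (P). It also shows that $\tilde\Delta$ has principal symbol $-|D\varphi_\tau^{-T}\xi|^2I$.

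\smallskip

\noindent{\bf Proof of \eqref{tame}.} Let $0\le\tau\le1$. By the above, $Q=\Phi^{-1}ZP$ and $S=Z^{-1}P\Phi$ are matrix operators of order zero, and $SQw=w$. Put $\tilde a=(D\varphi_\tau)^{-1}\,a\circ\varphi_\tau$. This field is divergence-free, and its Sobolev norms are controlled by those of $a$. We have
$$
Z^{-1}B(a,Zw)=S(\tilde a\cdot\nabla Qw)=\tilde a\cdot\nabla w+[S,\tilde a\cdot\nabla]Qw .
$$
For the first term, \eqref{tame} is the usual energy estimate \cite{KP}.

For the second, write $S(be^{ik\cdot x})=\sum_ls_l(k)b\,e^{i(k+l)\cdot x}$, and let $\langle k\rangle=1+|k|$. The symbol estimates give, for every $N$,
$$
|s_l(k)|\leq C_N\langle l\rangle^{-N},\qquad|s_l(k+m)-s_l(k)|\leq C_N\langle l\rangle^{-N}\frac{|m|}{\langle k\rangle}.
$$
The block of $[S,e^{im\cdot x}\d_\mu]$ from frequency $k$ to $k+m+l$ is
$$
ik_\mu\big(s_l(k+m)-s_l(k)\big)-il_\mu s_l(k).
$$
For every $N$ it is bounded by $C_N\langle l\rangle^{-N}\min\{\langle k\rangle,\langle m\rangle\}$. Moreover,
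$$
\langle k+m+l\rangle^j\min\{\langle k\rangle,\langle m\rangle\}\leq C\langle l\rangle^j\big(\langle m\rangle\langle k\rangle^j+\langle m\rangle^j\langle k\rangle\big),
$$
and the first term suffices if $j=0$. For $r>n/2+1$, the sum $\sum\langle m\rangle|\hat g_m|$ is bounded by the $H^r$ norm of $g$. Young's inequality for convolutions therefore gives
$$
\|[S,\tilde a\cdot\nabla]Qw\|_{H^j}\leq C\big(\|a\|_r\|w\|_j+\|a\|_j\|w\|_r\big),
$$
without the second term if $j=0$. This proves \eqref{tame}.

\end{document}
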